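\documentclass[12pt,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{babel,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{assumption*}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation*}{Notation}
\DeclareMathOperator{\divx}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Perfect isotropic cloaks]{Perfect isotropic cloaks and prescribed
boundary responses from very contrasted conductivity inhomogeneities}
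\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We ask which boundary measurements can be produced by a conductivity that is
bounded below and integrable, but not bounded above. In dimension $d\geq3$, we
show that every symmetric kernel which is continuous off the diagonal, has a
finite second moment and is at least $c|x-y|^{-d}$, is exactly the kernel of the
Dirichlet-to-Neumann map of such a conductivity. The conductivity can be chosen
scalar. It follows that perfect cloaks can be made of isotropic material. Any
smooth shell can be filled with a scalar conductivity of this class so that the
potential outside is unperturbed and the field in the enclosed region vanishes,
for all boundary data and whatever that region contains. The realisation result
is false in the plane, and in dimension three it is false if $L^{1}$ is replaced
by $L^{p}$ for any $p>1$.

\section{The general framework}

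Let $\Omega$ be a bounded, connected Lipschitz domain in $\R^{d}$, $d\geq2$. Its
background conductivity $\gamma_{0}$ is a smooth field of symmetric positive
definite matrices on $\overline{\Omega}$. We compare the background potential
$u_{0}$ with the potential $u$ of a modified conductivity $\gamma$, either when a
voltage $g\in H^{1/2}(\partial\Omega)$ is applied,
\begin{equation}\label{eq:diri}
\begin{cases}
\divx(\gamma_{0}\nabla u_{0})=0 & \text{in }\Omega,\\
u_{0}=g & \text{on }\partial\Omega,
\end{cases}
\qquad
\begin{cases}
\divx(\gamma\nabla u)=0 & \text{in }\Omega,\\
u=g & \text{on }\partial\Omega,
\end{cases}
\end{equation}
or when a current $j\in H^{-1/2}(\partial\Omega)$ of zero mean is injected,
\begin{equation}\label{eq:neum}
\begin{cases}
\divx(\gamma_{0}\nabla u_{0})=0 & \text{in }\Omega,\\
\gamma_{0}\nabla u_{0}\cdot n=j & \text{on }\partial\Omega,
\end{cases}
\qquad
\begin{cases}
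\divx(\gamma\nabla u)=0 & \text{in }\Omega,\\
\gamma\nabla u\cdot n=j & \text{on }\partial\Omega.
\end{cases}
\end{equation}
In \eqref{eq:neum} both potentials have zero mean on $\partial\Omega$.

\begin{defn}
A field $\gamma$ of symmetric matrices on an open set $\omega$ is an
\emph{admissible} conductivity if $\gamma\in L^{1}(\omega)$ and
$\gamma\geq\lambda I$ a.e.\ for some $\lambda>0$. It is \emph{regular} if in
addition $\gamma\in C^{\infty}(\overline{\omega})$. Scalars are identified with
multiples of the identity. For $u\in H^{1}(\omega)$ we set
\[
E_{\gamma}(u)=\int_{\omega}\gamma\nabla u\cdot\nabla u\dd x\in[0,\infty].
\]
\end{defn}

Suppose that $\gamma$ is admissible on $\Omega$ and equals $\gamma_{0}$ near
$\partial\Omega$. The solution of \eqref{eq:diri} is the unique minimiser of
$E_{\gamma}$ among functions with trace $g$. The solution of \eqref{eq:neum} is
the unique normalised minimiser of $E_{\gamma}(u)-2\langle j,u\rangle$. In both
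cases $\gamma\nabla u$ is integrable and divergence free in the sense of
distributions.

The inhomogeneities will occupy a set $\omega$ of the following kind.

\begin{assumption*}
The following notation and hypotheses are in force throughout.
\begin{enumerate}
\item The set $\omega\subset\R^{d}$ is open, bounded and connected. Its boundary
$\Gamma$ is of class $C^{\infty}$, and may have several components.
\item The set $\Sigma$ is connected, and is the union of $\Gamma$ and of finitely
many smooth arcs. These arcs lie in $\omega$ except for their end points, where
they meet $\Gamma$ transversally. If $\Gamma$ is connected, $\Sigma=\Gamma$.
\end{enumerate}
\end{assumption*}

\begin{defn}
The \emph{response} of an admissible conductivity $\gamma$ on $\omega$ is the
quadratic form of its Dirichlet-to-Neumann map,
\[
Q_{\gamma}(f)=\min\left\{E_{\gamma}(u):u\in H^{1}(\omega),\ u|_{\Gamma}=f\right\},
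\qquad f\in H^{1/2}(\Gamma).
\]
A \emph{kernel} is a symmetric lower semicontinuous function $J$ with values in
$[0,\infty]$, defined on $\Gamma\times\Gamma$ away from the diagonal. We write
\[
\D_{J}(f)=\frac12\iint J(x,y)\left(f(x)-f(y)\right)^{2},\qquad
N(J)=\frac12\iint J(x,y)\,|x-y|^{2}.
\]
Unless another set is indicated, double integrals are taken over
$\Gamma\times\Gamma$ for the surface measure.
\end{defn}

The associated bilinear forms are denoted by the same letters. If $X_{1},\dots,X_{d}$
are the coordinate functions, then $N(J)=\sum_{i}\D_{J}(X_{i})$. If $N(J)<\infty$
and $f,g$ are Lipschitz functions with disjoint supports, then
\begin{equation}\label{eq:disjoint}
\D_{J}(f,g)=-\iint J(x,y)f(x)g(y).
\end{equation}
For regular conductivities the response has a kernel. This is the classical
Douglas formula \cite{Doob}; see also \cite{GKS}.

\begin{lem}\label{lem:douglas}
Let $d\geq3$ and let $\gamma$ be regular. Then $Q_{\gamma}=\D_{J_{\gamma}}$ for a
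kernel $J_{\gamma}$ which is smooth off the diagonal and satisfies
$C^{-1}|x-y|^{-d}\leq J_{\gamma}(x,y)\leq C|x-y|^{-d}$. The Poisson kernel $P$ of
$\gamma$ satisfies $0<P(z,y)\leq C\dist(z,\Gamma)\,|z-y|^{-d}$.
\end{lem}

\begin{proof}
See appendix~\ref{app:A}.
\end{proof}

Our main result is that any positive kernel can be added to a given response,
without error, by raising the conductivity near $\Sigma$.

\begin{thm}\label{thm:main}
Let $d\geq3$. Let $\gamma_{1}$ be a regular conductivity on $\omega$, let $R$ be a
kernel with $\inf R>0$ and $N(R)<\infty$, and let $U$ be an open neighbourhood of
$\Sigma$. There exists a scalar function $w\geq0$, smooth in
$\omega\setminus\Sigma$ and zero outside $U$, such that $\gamma=\gamma_{1}+w$
satisfies
\[
Q_{\gamma}=Q_{\gamma_{1}}+\D_{R}\quad\text{on }H^{1/2}(\Gamma),
\qquad\text{and}\qquad \|w\|_{L^{1}(\omega)}\leq C\,N(R).
\]
The constant $C$ depends on $\omega$ and $\Sigma$ only. Moreover, for
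$f\in C^{2}(\Gamma)$, $Q_{\gamma}(f)$ is also the infimum of $E_{\gamma}$ over the
Lipschitz functions with trace $f$.
\end{thm}

\begin{cor}\label{cor:range}
Let $d\geq3$, and let $J$ be a kernel with $N(J)<\infty$ and
$J(x,y)\geq c|x-y|^{-d}$ for some $c>0$. There is an admissible scalar
conductivity $\gamma$, smooth in $\omega\setminus\Sigma$, such that
$Q_{\gamma}=\D_{J}$.
\end{cor}

\begin{proof}
By lemma~\ref{lem:douglas}, a small enough constant conductivity $\gamma_{1}$
satisfies $J_{\gamma_{1}}\leq\frac{c}{2}|x-y|^{-d}$. Apply theorem~\ref{thm:main}
with $R=J-J_{\gamma_{1}}$.
\end{proof}

\begin{rem}
The hypotheses are close to being necessary. For any admissible $\gamma$ one has
$Q_{\gamma}(|f|)\leq Q_{\gamma}(f)$. In view of \eqref{eq:disjoint}, a response
therefore cannot be represented by a continuous function $J$ that takes negative
values. Also $N(J)=\sum_{i}Q_{\gamma}(X_{i})\leq\int_{\omega}\tr\gamma$, so the
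second moment must be finite. Corollary~\ref{cor:range} applies to the response of
every smooth anisotropic conductivity, and to the fractional kernels
$|x-y|^{1-d-2s}$ with $\frac12\leq s<1$.

The last assertion of theorem~\ref{thm:main} excludes a Lavrentiev gap. For smooth
data the minimiser is a limit in energy of Lipschitz functions, so the result is
the same for both usual definitions of the weighted Sobolev space.
\end{rem}

Since $\Gamma$ need not be connected, the interaction between the two sides of a
shell can be prescribed as well. This yields a perfect cloak.

\begin{thm}\label{thm:cloak}
Let $d\geq3$. Let $D\Subset K\Subset\Omega$ be smooth open sets such that
$\omega=K\setminus\overline{D}$ is connected, and let $x_{0}\in K$. There is an
admissible scalar conductivity $\gamma_{c}$ on $\omega$, smooth in
$\omega\setminus\Sigma$, with the following property. Let $a$ be any admissible
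conductivity on $D$, and set
\[
\gamma=\gamma_{0}\text{ in }\Omega\setminus K,\qquad
\gamma=\gamma_{c}\text{ in }\omega,\qquad \gamma=a\text{ in }D.
\]
Then for every $g$ in \eqref{eq:diri}, and for every $j$ in \eqref{eq:neum},
\[
u=u_{0}\quad\text{in }\Omega\setminus K,\qquad u=u_{0}(x_{0})\quad\text{in }D.
\]
\end{thm}

The shell may be arbitrarily thin, and $\gamma_{0}$ may be anisotropic. Our last
result shows that the dimension and the exponent cannot be changed freely in
corollary~\ref{cor:range}.

\begin{thm}\label{thm:sharp}
Let $d\geq2$. There is a kernel $J$, continuous off the diagonal and comparable to
$|x-y|^{-d}$, with the following property. If $p\geq1$ and $p>\frac{d-1}{2}$, no
admissible conductivity $\gamma\in L^{p}(\omega)$, scalar or not, satisfies
$Q_{\gamma}=\D_{J}$.
\end{thm}

Thus corollary~\ref{cor:range} fails when $d=2$, and $L^{1}$ is the optimal
Lebesgue space when $d=3$.

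The class of conductivities used here comes from the study of small
inhomogeneities. A representation formula for inclusions of small volume and
bounded contrast was obtained in \cite{CV}, and one for inclusions of small
diameter and arbitrary contrast in \cite{NV}. Capdeboscq and Ong \cite{CO} showed
that, for arbitrary shapes and unbounded contrasts, the perturbation is controlled
by the $L^{1}$ norm of $\gamma+\gamma_{0}\gamma^{-1}\gamma_{0}$ on the inclusion.
They derived a polarisation formula under additional $L^{p}$ hypotheses. That
$L^{1}$ norm is finite for every admissible conductivity. The theorems above
describe what can happen when nothing more is assumed.

A scalar conductivity is determined by its response if it is smooth \cite{SU} or
Lipschitz \cite{CR}, and in the plane if it is bounded above and below \cite{AP}.
A recent preprint \cite{OAI} gives two distinct scalar conductivities in dimension
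three, bounded above and below, with the same response. As regards contrast, that
statement is stronger than ours. Our results are of another kind: the response is
prescribed in advance, and the hidden object is arbitrary. The perfect cloaks of
Greenleaf, Lassas and Uhlmann \cite{GLU} are anisotropic, and their resistivity is
not integrable; see also \cite{ALP,KSVW}. The isotropic cloaks known to us
\cite{AKLL,GKLU} are approximate. To our knowledge theorem~\ref{thm:cloak} gives the
first exact one. In the plane, kernels of responses are known to satisfy
determinant inequalities beyond positivity \cite{IM}.

That thin conducting fibres create nonlocal interactions is well known
\cite{BB,FK,Mosco}. The work closest to theorem~\ref{thm:main} is that of
Camar-Eddine and Seppecher \cite{CS}. They proved that in dimension three the Mosco
closure of isotropic conduction energies consists of all Dirichlet forms that vanish
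on constants. Lemma~\ref{lem:wires} below is a variant of their fibre construction,
with a direct proof and an $L^{1}$ bound. What is new is the passage from
approximation to equality.

\begin{rem}
Several questions are not settled here. Our cloak is unbounded, and we do not know
whether a perfect cloak of bounded contrast exists. We do not treat kernels that
fail the lower bound of corollary~\ref{cor:range}. For $d\geq4$, we do not know
whether that corollary holds in $L^{p}$ with $1<p\leq\frac{d-1}{2}$.
\end{rem}

The next example shows that exact invisibility occurs arbitrarily close to the
background in $L^{1}$.

\begin{example}
Let $d\geq3$, $\omega\Subset\Omega$ and $0<\eps<1$. Apply theorem~\ref{thm:main} with
$\gamma_{1}=(1-\eps)\gamma_{0}$ and $R=\eps J_{\gamma_{0}}$. The resulting
conductivity satisfies
\[
\gamma\geq(1-\eps)\gamma_{0},\qquad
\|\gamma-\gamma_{0}\|_{L^{1}(\omega)}\leq C\eps,\qquad Q_{\gamma}=Q_{\gamma_{0}},
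\]
and equals $(1-\eps)\gamma_{0}$ in $\omega\setminus U$. Extended by $\gamma_{0}$, it
leaves every solution of \eqref{eq:diri} and \eqref{eq:neum} unchanged outside
$\omega$. It is scalar when $\gamma_{0}$ is.
\end{example}

The proof of theorem~\ref{thm:main} rests on three observations.
\begin{enumerate}
\item A nonlocal interaction placed on a surface close to $\Gamma$ adds almost all
of its energy to the response, and raises the kernel at each point by little more
than the intended amount.
\item Such an interaction can be imitated by wires. As they stay away from
$\Gamma$, the resulting kernels converge uniformly.
\item The target kernel can therefore be approached from below. The error is again
a positive kernel, and can be corrected in the same way.
\end{enumerate}
The first two are combined in the following statement.

\begin{prop}\label{prop:step}
Let $d\geq3$. There is a constant $C_{0}$, depending on $\omega$ and $\Sigma$ only,
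with the following property. Let $\gamma$ be regular, let $S\geq0$ be symmetric and
continuous on the whole of $\Gamma\times\Gamma$, let $U$ be an open neighbourhood of
$\Sigma$, and let $\eps>0$. There exist a non-negative
$w\in C_{c}^{\infty}(\omega\cap U)$ and an open neighbourhood $U'$ of $\Sigma$ such
that
\begin{enumerate}
\item[(a)] $\|w\|_{L^{1}(\omega)}\leq C_{0}N(S)+\eps$;
\item[(b)] $J_{\gamma+w}\leq J_{\gamma}+S+\eps$ off the diagonal;
\item[(c)] $N(J_{\gamma+w})\geq N(J_{\gamma})+N(S)-\eps$;
\item[(d)] for every $u\in C^{1}(\overline{\omega})$ there is a Lipschitz function
$\tilde{u}$, equal to $u$ in $\overline{\omega}\cap U'$, such that
\[
E_{\gamma+w}(\tilde{u})\leq E_{\gamma}(u)+\D_{S}(u|_{\Gamma})+\eps\|u\|_{C^{1}}^{2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
See section~\ref{sec:step}.
\end{proof}

Granting this proposition, we can complete the proofs of theorems~\ref{thm:main}
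and~\ref{thm:cloak}.

\begin{proof}[End of the proof of theorem~\ref{thm:main}]
Set $J=J_{\gamma_{1}}+R$, $\eps_{0}=N(R)$ and $U_{1}=U$. We construct regular
conductivities $\gamma_{1}\leq\gamma_{2}\leq\cdots$ such that
$R_{k}=J-J_{\gamma_{k}}$ is a kernel with
\begin{equation}\label{eq:induction}
\inf R_{k}>0,\qquad N(R_{k})\leq\eps_{k-1}.
\end{equation}
This holds for $k=1$. Suppose that $\gamma_{k}$ and a neighbourhood $U_{k}$ of
$\Sigma$ have been chosen. Let $M_{k}$ be the norm, from $C^{2}(\Gamma)$ to
$C^{1}(\overline{\omega})$, of the solution operator of the Dirichlet problem for
$\gamma_{k}$. Choose $\eps_{k}>0$ with $\eps_{k}\leq\eps_{k-1}/2$ and
$\eps_{k}M_{k}^{2}\leq1/k$.

The functions $\xi\mapsto\inf_{\zeta}\left(R_{k}(\zeta)+n|\xi-\zeta|\right)$ are
symmetric and continuous on $\Gamma\times\Gamma$, and they increase to $R_{k}$ off
the diagonal as $n\to\infty$. Multiplying one of them by $1-\vartheta$, with
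$\vartheta>0$ small, we obtain a continuous $S_{k}$ such that
\[
0\leq S_{k}\leq(1-\vartheta)R_{k},\qquad N(S_{k})\geq N(R_{k})-\eps_{k}/2.
\]
Apply proposition~\ref{prop:step} to $\gamma_{k}$, $S_{k}$ and $U_{k}$, with
$\eps<\min(\eps_{k}/2,\vartheta\inf R_{k})$. It provides $w_{k}$ and $U_{k}'$. Set
\[
\gamma_{k+1}=\gamma_{k}+w_{k},\qquad
U_{k+1}=U_{k}\cap U_{k}'\cap\left\{\dist(\cdot,\Sigma)<1/k\right\}.
\]
By (b), $R_{k+1}\geq\vartheta\inf R_{k}-\eps>0$. By (c),
$N(R_{k+1})\leq N(R_{k})-N(S_{k})+\eps\leq\eps_{k}$. This is \eqref{eq:induction}
for $k+1$.

Let $w=\sum_{k}w_{k}$ and $\gamma=\gamma_{1}+w$. The sum is locally finite in
$\omega\setminus\Sigma$, and vanishes outside $U$. By (a),
$\|w_{k}\|_{L^{1}}\leq(C_{0}+1)\eps_{k-1}$, so that
\begin{equation}\label{eq:tail}
\sum_{i>k}\|w_{i}\|_{L^{1}}\leq2(C_{0}+1)\eps_{k}\qquad\text{for all }k\geq0.
\end{equation}
The case $k=0$ is the announced bound on $w$.

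Let $f\in H^{1/2}(\Gamma)$. Since $\sum_{k}N(R_{k})<\infty$, we have
$J_{\gamma_{k}}\to J$ almost everywhere. As $J_{\gamma_{k}}\leq J$, Fatou's lemma gives
\[
\lim_{k\to\infty}Q_{\gamma_{k}}(f)=\D_{J}(f).
\]
Now $Q_{\gamma_{k}}\leq Q_{\gamma}$, hence $\D_{J}(f)\leq Q_{\gamma}(f)$. Conversely,
suppose that $\D_{J}(f)<\infty$. The minimisers $u_{k}$ for $\gamma_{k}$ are bounded
in $H^{1}(\omega)$, and a subsequence converges weakly to some $u$ with trace $f$.
For each $i$, along this subsequence,
\[
E_{\gamma_{i}}(u)\leq\liminf_{k}E_{\gamma_{i}}(u_{k})
\leq\lim_{k}E_{\gamma_{k}}(u_{k})=\D_{J}(f).
\]
By monotone convergence $E_{\gamma}(u)\leq\D_{J}(f)$. We have shown that
$Q_{\gamma}=\D_{J}=Q_{\gamma_{1}}+\D_{R}$.

Finally let $f\in C^{2}(\Gamma)$, and let $\tilde{u}_{k}$ be the Lipschitz function
associated with $u_{k}$ by (d) at step $k$. It equals $u_{k}$ in $U_{k}'$, which
contains the supports of all $w_{i}$ with $i>k$. By (d) and \eqref{eq:tail},
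\[
E_{\gamma}(\tilde{u}_{k})\leq Q_{\gamma_{k}}(f)+\D_{S_{k}}(f)
+(2C_{0}+3)\,\eps_{k}M_{k}^{2}\,\|f\|_{C^{2}}^{2}.
\]
Since $J_{\gamma_{k}}+S_{k}\leq J$, the right-hand side is at most
$Q_{\gamma}(f)+O(1/k)$.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{thm:cloak}]
Here $\Gamma=\partial K\cup\partial D$, and $K$ is connected. Let $J_{0}$ and $P_{0}$
be the kernel and the Poisson kernel of $\gamma_{0}$ in $K$. Set
$\alpha=P_{0}(x_{0},\cdot)$ on $\partial K$ and $\beta=1/|\partial D|$ on
$\partial D$. Both are smooth, positive probability densities. For $\kappa>0$, define
a symmetric function by
\[
J(x,y)=\begin{cases}
J_{0}(x,y)-\kappa\,\alpha(x)\alpha(y) & x,y\in\partial K,\\
|x-y|^{-d}-\kappa\,\beta^{2} & x,y\in\partial D,\\
\kappa\,\alpha(x)\,\beta & x\in\partial K,\ y\in\partial D.
\end{cases}
\]
If $\kappa$ is small, lemma~\ref{lem:douglas} shows that $J$ is comparable to
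$|x-y|^{-d}$. Let $\gamma_{c}$ be the conductivity given by
corollary~\ref{cor:range}. Let $F$ equal $f$ on $\partial K$ and $f'$ on
$\partial D$. When the squares in $\D_{J}(F)$ are expanded, the terms
$\kappa\int\alpha f^{2}$ and $\kappa\int\beta f'^{2}$ cancel, and there remains
\begin{equation}\label{eq:cloak}
Q_{\gamma_{c}}(F)=\D_{J_{0}}(f)
+\frac12\iint_{\partial D\times\partial D}\frac{(f'(x)-f'(y))^{2}}{|x-y|^{d}}
+\kappa\Big(\int_{\partial K}\alpha f-\int_{\partial D}\beta f'\Big)^{2}.
\end{equation}

Given $v\in H^{1}(\Omega)$, let $\hat{v}$ coincide with $v$ outside $K$ and solve the
background equation in $K$. By \eqref{eq:cloak},
\[
E_{\gamma}(v)\geq\int_{\Omega\setminus K}\gamma_{0}\nabla v\cdot\nabla v\dd x
+\D_{J_{0}}(v|_{\partial K})=E_{\gamma_{0}}(\hat{v}),
\]
and $v=\hat{v}$ on $\partial\Omega$. So the minimum for $\gamma$ is at least the
minimum for $\gamma_{0}$, in both \eqref{eq:diri} and \eqref{eq:neum}.

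Now let $v$ equal $u_{0}$ outside $K$, the constant $u_{0}(x_{0})$ in $D$, and the
minimiser of $E_{\gamma_{c}}$ with these traces in $\omega$. Because
$\int_{\partial K}\alpha u_{0}=u_{0}(x_{0})$, the last two terms of \eqref{eq:cloak}
vanish. The energy in $D$ vanishes too. Hence $E_{\gamma}(v)=E_{\gamma_{0}}(u_{0})$,
and $v$ is the minimiser $u$.
\end{proof}

\begin{rem}
The contents of $D$ enter this proof only through an energy that is unchanged when a
constant is added to the potential. The potential outside $K$ is therefore also
unperturbed if $D$ contains perfect insulators, perfect conductors, or a source in
$L^{2}(D)$ of zero mean. One may also replace $J_{0}$ by any kernel on $\partial K$
as in corollary~\ref{cor:range}. The shell then displays that response, whatever it
encloses.
\end{rem}

The remaining sections are organised in this way. Section~\ref{sec:layer} contains
the estimates for a nonlocal layer. In section~\ref{sec:step} the layer is replaced
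by wires, which proves proposition~\ref{prop:step}. Section~\ref{sec:properties}
establishes a property of the responses of more integrable conductivities, and
section~\ref{sec:example} gives a kernel without this property, which proves
theorem~\ref{thm:sharp}.

\section{A priori estimates for a nonlocal layer}\label{sec:layer}

\begin{notation*}
In this section and the next, $d\geq3$, and $\gamma$ and $S$ are as in
proposition~\ref{prop:step}. We write $u_{f}$ for the minimiser of $E_{\gamma}$ with
trace $f$. The constants $C$ may depend on $\omega$, $\Sigma$, $\gamma$ and $S$.
\end{notation*}

Let $\tau$ solve $-\divx(\gamma\nabla\tau)=1$ in $\omega$, with $\tau=0$ on $\Gamma$.
It is smooth up to the boundary, and $m=-\gamma\nabla\tau\cdot n$ is positive on
$\Gamma$ by Hopf's lemma. For small $h>0$, the level set $\Gamma_{h}=\{\tau=h\}$ is a
smooth hypersurface close to $\Gamma$. Following the inward normals defines a
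diffeomorphism $\pi_{h}:\Gamma\to\Gamma_{h}$, which is within $O(h)$ of the identity
in $C^{1}$. We put $T_{h}u=u\circ\pi_{h}$, and introduce
\[
E^{h}(u)=E_{\gamma}(u)+\D_{S}(T_{h}u),\qquad
Q^{h}(f)=\min\left\{E^{h}(u):u\in H^{1}(\omega),\ u|_{\Gamma}=f\right\}.
\]
Since $S$ is bounded, $\D_{S}$ is continuous on $L^{2}(\Gamma)$, and $E^{h}$ is
continuous on $H^{1}(\omega)$.

\begin{lem}\label{lem:layer}
Let $\eps>0$. For all sufficiently small $h$,
\begin{equation}\label{eq:onesided}
Q_{\gamma}(f,g)-Q^{h}(f,g)\leq\iint\left(S(x,y)+\eps\right)f(x)g(y)
\end{equation}
for all non-negative $f,g\in C^{\infty}(\Gamma)$, and
\begin{equation}\label{eq:moment}
\sum_{i=1}^{d}Q^{h}(X_{i})\geq N(J_{\gamma})+N(S)-\eps.
\end{equation}
\end{lem}

\begin{proof}
Set $P_{h}f=T_{h}u_{f}$. For $\psi\in L^{2}(\Gamma)$, set $G_{h}\psi=T_{h}v$, where
$v\in H_{0}^{1}(\omega)$ solves
\begin{equation}\label{eq:green}
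E_{\gamma}(v,\varphi)=\int_{\Gamma}\psi\,T_{h}\varphi\dd\sigma
\qquad\text{for all }\varphi\in H_{0}^{1}(\omega).
\end{equation}
Both operators preserve positivity, by the maximum principle. To estimate them, let
$\mu_{h}$ be the measure on $\Gamma_{h}$ with density
$\gamma\nabla\tau\cdot\nabla\tau/|\nabla\tau|$. Its pull-back by $\pi_{h}$ is
$(1+O(h))\,m\dd\sigma$. The function $\tau_{h}=\min(\tau,h)$ belongs to
$H_{0}^{1}(\omega)$, and for all $v\in H^{1}(\omega)$
\[
E_{\gamma}(\tau_{h},v)=\int_{\{\tau<h\}}v\dd x+\int_{\Gamma_{h}}v\dd\mu_{h}
-\int_{\Gamma}m\,v\dd\sigma.
\]
For $v=u_{f}$ the left-hand side is zero. For the solution of \eqref{eq:green} it
equals $h\int_{\Gamma}\psi$. Consequently, when $f,\psi\geq0$,
\begin{equation}\label{eq:L1}
\int_{\Gamma}m\,P_{h}f\leq(1+Ch)\int_{\Gamma}m\,f,\qquad
\|G_{h}\psi\|_{L^{1}(\Gamma)}\leq Ch\,\|\psi\|_{L^{1}(\Gamma)}.
\end{equation}

Let $\mathsf{S}$ be the integral operator with kernel $S$, and let
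$s=\mathsf{S}1\geq0$. Then
$\D_{S}(\phi,\phi')=\int_{\Gamma}(s\phi-\mathsf{S}\phi)\phi'$. Let $f\geq0$, and let
$u$ minimise $E^{h}$ with trace $f$. The positive part of $u$ has the same trace and
no larger energy, so $u\geq0$ by uniqueness. The Euler--Lagrange equation says that
$u-u_{f}$ solves \eqref{eq:green} with $\psi=\mathsf{S}\phi-s\phi$, where
$\phi=T_{h}u$. Therefore
\[
0\leq\phi=P_{h}f+G_{h}(\mathsf{S}\phi-s\phi)\leq P_{h}f+G_{h}\mathsf{S}\phi.
\]
With \eqref{eq:L1} this gives, for small $h$, first
$\|\phi\|_{L^{1}}\leq C\|f\|_{L^{1}}$ and then
$\|G_{h}\mathsf{S}\phi\|_{L^{1}}\leq Ch\|f\|_{L^{1}}$.

Next, $Q^{h}(f,g)=E^{h}(u,u_{g})=Q_{\gamma}(f,g)+\D_{S}(\phi,P_{h}g)$. For $g\geq0$ we
may discard the term containing $s\phi$, and we obtain
\[
Q_{\gamma}(f,g)-Q^{h}(f,g)\leq\int_{\Gamma}(\mathsf{S}\phi)\,P_{h}g
\leq\int_{\Gamma}(\mathsf{S}P_{h}f)\,P_{h}g+Ch\,\|f\|_{L^{1}}\|g\|_{L^{1}}.
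\]
The last integral equals $\iint S^{h}(x,y)f(x)g(y)$, where
\begin{gather*}
S^{h}(x,y)=m(x)m(y)\iint\frac{S(a,b)}{m(a)m(b)}\dd\nu_{x}(a)\dd\nu_{y}(b),\\
\mathrm{d}\nu_{x}(a)=\frac{m(a)}{m(x)}\,P(\pi_{h}(a),x)\dd\sigma(a).
\end{gather*}
By the first inequality in \eqref{eq:L1}, the positive measure $\nu_{x}$ has mass at
most $1+Ch$. By lemma~\ref{lem:douglas}, its mass outside $B(x,\delta)$ is at most
$C_{\delta}h$ for small $h$. The function $S(a,b)/(m(a)m(b))$ is non-negative and
uniformly continuous. Hence $S^{h}\leq S+o(1)$ uniformly as $h\to0$, and
\eqref{eq:onesided} follows.

For \eqref{eq:moment}, fix a smooth $f$ and let $u^{h}$ minimise $E^{h}$ with trace
$f$. Comparison with $u_{f}$ shows that $\nabla u^{h}$ is bounded in $L^{2}$.
Integration along the normals gives
\[
\|T_{h}u^{h}-f\|_{L^{2}(\Gamma)}^{2}\leq Ch\,\|\nabla u^{h}\|_{L^{2}(\omega)}^{2}\to0.
\]
Thus $Q^{h}(f)\geq Q_{\gamma}(f)+\D_{S}(f)-o(1)$. It remains to sum over
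$f=X_{1},\dots,X_{d}$.
\end{proof}

\section{Proof of proposition~\ref{prop:step}}\label{sec:step}

\subsection{Replacing the layer by wires}

Let $\Sigma_{h}$ be the union of $\Gamma_{h}$ and of the parts of the arcs of $\Sigma$
that lie in $\{\tau\geq h\}$. There is a constant $C_{1}$, depending on $\omega$ and
$\Sigma$ only, such that for all small $h$ and all distinct $x,y\in\Gamma$, the points
$\pi_{h}(x)$ and $\pi_{h}(y)$ are joined in $\Sigma_{h}$ by a piecewise smooth path of
length less than $C_{1}|x-y|$. Indeed, if $x$ and $y$ lie in one component of
$\Gamma$, take the image of a geodesic. If they do not, $|x-y|$ is bounded below and
the arcs provide a path of bounded length.

We fix such an $h$, and an open set $V$ with $\Sigma_{h}\subset V\Subset\omega$.
Constants may now depend on $h$ and $V$.

\begin{lem}\label{lem:wires}
For every $\eps>0$ there exist a non-negative $w\in C_{c}^{\infty}(V)$ and an open
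neighbourhood $U'$ of $\Sigma$ with the following properties.
\begin{enumerate}
\item[(i)] $\|w\|_{L^{1}}\leq C_{1}^{2}N(S)+\eps$.
\item[(ii)] For every $u\in H^{1}(\omega)$,
\[
\D_{S}(T_{h}u)\leq\int_{\omega}w|\nabla u|^{2}+\eps\|u\|_{H^{1}}^{2}.
\]
\item[(iii)] For every $u\in C^{1}(\overline{\omega})$ there is a Lipschitz function
$\tilde{u}$, equal to $u$ in $\overline{\omega}\cap U'$, such that
\[
\|\tilde{u}-u\|_{H^{1}}\leq\eps\|u\|_{C^{1}},\qquad
\int_{\omega}w|\nabla\tilde{u}|^{2}\leq\D_{S}(T_{h}u)+\eps\|u\|_{C^{1}}^{2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The construction involves three small parameters $\rho$, $\delta$ and $r$, to be
chosen in that order. We take $2\rho<\dist(\Gamma_{h},\partial V)$, $\delta<1$ and
$r<\rho$.

\emph{The wires.} Choose finitely many weights $t_{i}>0$ and points
$y_{i},y_{i}'\in\Gamma$ such that
\begin{equation}\label{eq:quadrature}
\Big|\sum_{i}t_{i}\,\Phi(y_{i},y_{i}')-\frac12\iint S\,\Phi\Big|
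\leq\delta\,\|\Phi\|_{\Lip}
\end{equation}
for all Lipschitz functions $\Phi$ on $\Gamma\times\Gamma$. Here and below the
Lipschitz norm includes the supremum norm. In particular $\sum_{i}t_{i}\leq C$. After
moving the points slightly, we may assume that the points $a_{i}=\pi_{h}(y_{i})$ and
$b_{i}=\pi_{h}(y_{i}')$ are all distinct and do not lie on $\Sigma$.

Since $d\geq3$, curves in general position do not meet. Perturbing paths in
$\Sigma_{h}$, we find pairwise disjoint, smooth, embedded arcs
$c_{i}:[0,L_{i}]\to V\setminus\Sigma$ from $a_{i}$ to $b_{i}$, parametrised by arc
length, with $L_{i}\leq C_{1}|y_{i}-y_{i}'|$.

Let $\eta\geq0$ be smooth, supported in the unit ball and of integral one, and let
$\eta_{s}=s^{-d}\eta(\cdot/s)$. Define
\begin{gather*}
w_{i}^{0}(z)=\int_{0}^{L_{i}}\eta_{r}(z-c_{i}(s))\dd s,\qquad
w_{i}^{1}(z)=\int_{r}^{\rho}\big(\eta_{s}(z-a_{i})+\eta_{s}(z-b_{i})\big)\dd s,\\
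w=\sum_{i}t_{i}\,(L_{i}+2\rho)\,(w_{i}^{0}+w_{i}^{1}).
\end{gather*}
One may think of $w_{i}^{0}$ as a wire of radius $r$, and of $w_{i}^{1}$ as two
funnels attaching its ends to the surrounding medium. For small $r$,
$w\in C_{c}^{\infty}(V)$. Since $\int(w_{i}^{0}+w_{i}^{1})\leq L_{i}+2\rho$,
\eqref{eq:quadrature} gives
\begin{equation}\label{eq:mass}
\|w\|_{L^{1}}\leq\sum_{i}t_{i}(L_{i}+2\rho)^{2}\leq C_{1}^{2}N(S)+C(\rho+\delta).
\end{equation}

\emph{The lower bound.} For $u\in H^{1}(\omega)$, write
$u^{s}(a)=\int\eta(\xi)\,u(a+s\xi)\dd\xi$. Both $|\partial_{s}u^{s}(a)|$ and
$|\nabla u^{s}(a)|$ are at most $\int\eta_{s}(z-a)|\nabla u(z)|\dd z$. We pass from
$u^{\rho}(a_{i})$ to $u^{r}(a_{i})$, then along $c_{i}$ to $u^{r}(b_{i})$, and then to
$u^{\rho}(b_{i})$. This shows that
\[
|u^{\rho}(a_{i})-u^{\rho}(b_{i})|\leq\int(w_{i}^{0}+w_{i}^{1})\,|\nabla u|.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:quadrature},
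\[
\int w|\nabla u|^{2}\geq\sum_{i}t_{i}\big(u^{\rho}(a_{i})-u^{\rho}(b_{i})\big)^{2}
\geq\D_{S}(T_{h}u^{\rho})-C_{\rho}\,\delta\,\|u\|_{L^{2}}^{2}.
\]
On a fixed neighbourhood of $\Gamma_{h}$, the function $u^{\rho}-u$ has $L^{2}$ norm at
most $C\rho\|u\|_{H^{1}}$ and $H^{1}$ norm at most $C\|u\|_{H^{1}}$. The multiplicative
trace inequality then gives
$\|T_{h}(u^{\rho}-u)\|_{L^{2}(\Gamma)}\leq C\rho^{1/2}\|u\|_{H^{1}}$. Hence
\begin{equation}\label{eq:lower}
\D_{S}(T_{h}u)\leq\int w|\nabla u|^{2}
+\big(C\rho^{1/2}+C_{\rho}\delta\big)\|u\|_{H^{1}}^{2}.
\end{equation}

\emph{The upper bound.} Let $\|u\|_{C^{1}}\leq1$. All limits $r\to0$ below are uniform
in such $u$. Prolong $c_{i}$ slightly at both ends, and let $s_{i}(z)$ be the parameter
of the point of the prolonged arc nearest to $z$. The function $s_{i}$ is smooth near
$c_{i}$, and $|\nabla s_{i}|=1$ on $c_{i}$. Put
\[
v_{i}=u(a_{i})+\frac{u(b_{i})-u(a_{i})}{L_{i}}\,s_{i}.
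\]
Let $\ell_{i}$ denote the distance to the original arc $c_{i}$. Define $\chi_{i}=1$
where $\ell_{i}\leq r$, $\chi_{i}=0$ where $\ell_{i}\geq\sqrt{r}$, and
$\chi_{i}=2\log\ell_{i}/\log r-1$ in between. For small $r$ the supports of the
$\chi_{i}$ are disjoint compact subsets of $V\setminus\Sigma$. We take for $U'$ the
complement of their union, and set
\[
\tilde{u}=u+\sum_{i}\chi_{i}\,(v_{i}-u).
\]
On the support of $w_{i}^{0}$ we have $\tilde{u}=v_{i}$. Therefore
\begin{equation}\label{eq:wire}
\int w_{i}^{0}|\nabla\tilde{u}|^{2}
=\frac{(u(b_{i})-u(a_{i}))^{2}}{L_{i}}+o(1)\qquad\text{as }r\to0.
\end{equation}

To treat the funnels, let $W_{i}\geq w_{i}^{1}$ be the function obtained by putting
$r=0$ in the definition of $w_{i}^{1}$. Then
\[
\int W_{i}=2\rho,\qquad W_{i}(z)\leq C\big(|z-a_{i}|^{1-d}+|z-b_{i}|^{1-d}\big).
\]
We claim that, for each $i$,
\begin{equation}\label{eq:funnel}
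\int(1+W_{i})\,|\nabla(\tilde{u}-u)|^{2}\to0\qquad\text{as }r\to0.
\end{equation}
In the proof of this claim, constants may depend on the arcs but not on $r$. The terms
$\chi_{k}\nabla(v_{k}-u)$ are bounded and their supports shrink to null sets, so their
contribution tends to zero. For the terms $(v_{k}-u)\nabla\chi_{k}$, we note that
\[
(1+W_{i})(v_{k}-u)^{2}\leq C\ell_{k}^{3-d}\qquad\text{on the support of }\chi_{k}.
\]
If $k\neq i$, this holds because $W_{i}$ is bounded near $c_{k}$ and $d\geq3$. If $k=i$,
it holds because $v_{i}-u$ is Lipschitz and vanishes at $a_{i}$ and $b_{i}$, while
$|z-a_{i}|$ and $|z-b_{i}|$ are at least $\ell_{i}(z)$. Now
$|\nabla\chi_{k}|\leq2/(\ell_{k}|\log r|)$ and $|\{\ell_{k}<t\}|\leq Ct^{d-1}$ for
$t\leq1$. A dyadic decomposition gives
\[
\int(1+W_{i})(v_{k}-u)^{2}|\nabla\chi_{k}|^{2}
\leq\frac{C}{|\log r|^{2}}\int_{\{r<\ell_{k}<1\}}\ell_{k}^{1-d}
\leq\frac{C}{|\log r|}.
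\]
This proves \eqref{eq:funnel}. In particular $\tilde{u}-u\to0$ in $H^{1}(\omega)$, and
$\int w_{i}^{1}|\nabla\tilde{u}|^{2}\leq2\rho+o(1)$.

We combine this with \eqref{eq:wire}, the bound $|u(b_{i})-u(a_{i})|\leq L_{i}$, and
\eqref{eq:quadrature}. With constants that are again independent of the arcs,
\begin{align}
\int w|\nabla\tilde{u}|^{2}
&\leq\sum_{i}t_{i}\big(u(b_{i})-u(a_{i})\big)^{2}+C\rho+o(1)\nonumber\\
&\leq\D_{S}(T_{h}u)+C(\rho+\delta)+o(1).\label{eq:upper}
\end{align}
The lemma follows from \eqref{eq:mass}, \eqref{eq:lower} and \eqref{eq:upper}, on
choosing $\rho$, then $\delta$, then $r$ small enough.
\end{proof}

\subsection{Uniform convergence of the kernels}

Let $w_{n}$ be the function given by lemma~\ref{lem:wires} for $\eps=1/n$.

\begin{lem}\label{lem:uniform}
For all $f\in C^{\infty}(\Gamma)$, $Q_{\gamma+w_{n}}(f)\to Q^{h}(f)$. Moreover
$J_{\gamma+w_{n}}-J_{\gamma}$ converges uniformly to a function $H$, continuous on
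$\Gamma\times\Gamma$, which satisfies
\[
\iint H(x,y)f(x)g(y)=Q_{\gamma}(f,g)-Q^{h}(f,g)
\qquad\text{for all }f,g\in C^{\infty}(\Gamma).
\]
\end{lem}

\begin{proof}
By (iii), $\limsup_{n}Q_{\gamma+w_{n}}(f)\leq E^{h}(u)$ for every
$u\in C^{\infty}(\overline{\omega})$ with trace $f$. Such functions are dense among the
$H^{1}$ functions with trace $f$, so the upper limit is at most $Q^{h}(f)$. The
minimisers $u_{n}$ for $\gamma+w_{n}$ are then bounded in $H^{1}(\omega)$, and (ii) gives
\[
Q_{\gamma+w_{n}}(f)\geq E^{h}(u_{n})-\tfrac1n\|u_{n}\|_{H^{1}}^{2}\geq Q^{h}(f)-o(1).
\]
This proves the first assertion.

Consider the quadratic forms $B_{n}=Q_{\gamma+w_{n}}-Q_{\gamma}$. They are non-negative.
Using $u_{f}$ as a competitor,
\[
0\leq B_{n}(f)\leq\|w_{n}\|_{L^{1}}\sup_{V}|\nabla u_{f}|^{2}
\leq C\|f\|_{H^{-s}(\Gamma)}^{2}.
\]
The last inequality holds for any fixed $s$, with $C$ independent of $n$, because of (i)
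and because $\nabla_{z}P(z,y)$ is smooth on $\overline{V}\times\Gamma$. By the
Cauchy--Schwarz inequality, the bilinear forms $B_{n}$ extend to $H^{-s}(\Gamma)$ with
bounded norms. Take $s$ so large that the Dirac mass $\delta_{x}$ is a Lipschitz function
of $x$ with values in $H^{-s}(\Gamma)$. The functions
$H_{n}(x,y)=-B_{n}(\delta_{x},\delta_{y})$ are then uniformly bounded and uniformly
Lipschitz, and
\[
B_{n}(f,g)=-\iint H_{n}(x,y)f(x)g(y).
\]
By \eqref{eq:disjoint}, $H_{n}=J_{\gamma+w_{n}}-J_{\gamma}$ off the diagonal. The first
assertion and polarisation show that $B_{n}(f,g)$ converges to
$Q^{h}(f,g)-Q_{\gamma}(f,g)$. The Arzel\`a--Ascoli theorem concludes the proof.
\end{proof}

\begin{proof}[End of the proof of proposition~\ref{prop:step}]
Choose $h$ so small that $\Sigma_{h}\subset U$, that lemma~\ref{lem:layer} holds with
$\eps/2$, and that
\[
|\D_{S}(T_{h}u)-\D_{S}(u|_{\Gamma})|\leq\tfrac{\eps}{2}\|u\|_{C^{1}}^{2}
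\qquad\text{for all }u\in C^{1}(\overline{\omega}).
\]
Choose $V\subset U$. We take $C_{0}=C_{1}^{2}$ and $w=w_{n}$, with $n$ large. Then (a)
follows from (i), and (d) follows from (iii).

Inequality \eqref{eq:onesided} holds for all non-negative $f$ and $g$, and $H$ is
continuous, so $H\leq S+\eps/2$ everywhere. Uniform convergence gives (b). Finally,
\[
N(J_{\gamma+w_{n}})=\sum_{i}Q_{\gamma+w_{n}}(X_{i})\to\sum_{i}Q^{h}(X_{i}),
\]
and (c) follows from \eqref{eq:moment}.
\end{proof}

\section{Properties of the response when $\gamma\in L^{p}$}\label{sec:properties}

We now allow $d\geq2$. When $\gamma$ is sufficiently integrable, the interaction between
two separated parts of $\Gamma$ is very close to having finite rank. For bounded
coefficients this is proved by iterating Caccioppoli's inequality \cite{BH}. We combine
that idea with radial cut-off functions adapted to the solution, as in \cite{BS}.

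\begin{prop}\label{prop:rank}
Let $\gamma\in L^{p}(\omega)$ be admissible, with $p\geq1$ and
$\theta=\frac{d-1}{2p}<1$. Let $z\in\Gamma$ and $r>0$, and let $Y$ be the space of
Lipschitz functions on $\Gamma$ that vanish in $B(z,2r)$. For all integers $k,n\geq1$
there is a subspace $Y_{k,n}\subset Y$ of codimension at most $kn$ such that
\[
|Q_{\gamma}(f,g)|\leq C_{k}\,n^{-k(1-\theta)/d}\,\|f\|_{\Lip}\,\|g\|_{\Lip}
\]
for all $f\in Y_{k,n}$ and all Lipschitz $g$ supported in $B(z,r/2)$. The constant
$C_{k}$ does not depend on $n$.
\end{prop}

\begin{proof}
Write $B_{t}=B(z,t)$. Let $u$ be the minimiser with trace $f\in Y$. It depends linearly
on $f$, and $E_{\gamma}(u)\leq C\|f\|_{\Lip}^{2}$. We extend $u$ and $\gamma$ by zero to
$B_{2r}\setminus\omega$, so that $u\in H^{1}(B_{2r})$, and we set
\[
e(t)=\int_{B_{t}}\gamma\nabla u\cdot\nabla u\dd x.
\]
Let $r_{i}=r(1+i/k)$. We define $Y_{k,n}$ by requiring that, for each $i=1,\dots,k$, the
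function $u$ be orthogonal in $L^{2}(B_{r_{i}})$ to the first $n$ Neumann eigenfunctions
of the Laplacian in $B_{r_{i}}$. By Weyl's law and the lower bound on $\gamma$,
\[
\|u\|_{L^{2}(B_{r_{i}})}^{2}\leq Cn^{-2/d}\,\|\nabla u\|_{L^{2}(B_{r_{i}})}^{2}
\leq Cn^{-2/d}e(r_{i}).
\]
By Fubini's theorem and Chebyshev's inequality, there is a set
$A\subset(r_{i-1},r_{i})$ of measure at least $r/(2k)$ such that, for all $t\in A$,
\begin{gather*}
\|\gamma\|_{L^{p}(\partial B_{t})}\leq C_{k},\qquad
\|u\|_{H^{1}(\partial B_{t})}^{2}\leq C_{k}\,e(r_{i}),\\
\|u\|_{L^{2}(\partial B_{t})}^{2}\leq C_{k}\,n^{-2/d}e(r_{i}).
\end{gather*}
Let $p'$ be the conjugate exponent of $p$. On a sphere of dimension $d-1$, the
Gagliardo--Nirenberg inequality reads
$\|u\|_{L^{2p'}}\leq C\|u\|_{H^{1}}^{\theta}\|u\|_{L^{2}}^{1-\theta}$. This includes the
case $d=2$, $p=1$. With H\"older's inequality it gives
\[
\int_{\partial B_{t}}|\gamma|\,u^{2}\leq C_{k}\,n^{-2(1-\theta)/d}e(r_{i})
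\qquad\text{for }t\in A.
\]
Let $\chi$ be the radial function equal to one in $B_{r_{i-1}}$, with radial derivative
$-1_{A}/|A|$. It vanishes outside $B_{r_{i}}$. The last estimate shows that $\chi^{2}u$
has finite energy, and its trace on $\Gamma$ is zero. It is therefore a legitimate test
function, and Caccioppoli's inequality yields
\[
e(r_{i-1})\leq4\int u^{2}\,\gamma\nabla\chi\cdot\nabla\chi\dd x
\leq C_{k}\,n^{-2(1-\theta)/d}e(r_{i}).
\]
After $k$ iterations, $e(r)\leq C_{k}\,n^{-2k(1-\theta)/d}\|f\|_{\Lip}^{2}$. Finally, let
$\tilde{g}$ be a Lipschitz extension of $g$, supported in $B_{r}$, of comparable norm. Then
\[
|Q_{\gamma}(f,g)|=|E_{\gamma}(u,\tilde{g})|\leq C\,e(r)^{1/2}\,\|g\|_{\Lip}.\qedhere
\]
\end{proof}

\section{An example}\label{sec:example}

We construct the kernel announced in theorem~\ref{thm:sharp}. Take two distinct points
$z,z'\in\Gamma$, and let $r=|z-z'|/4$. In $\Gamma\cap B(z',r/2)$, choose pairwise disjoint
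balls of radii $ci^{-2}$, $i\geq1$. In the $i$th ball choose a Lipschitz function $f_{i}$
with
\[
|f_{i}|\leq1,\qquad\int_{\Gamma}f_{i}=0,\qquad\|f_{i}\|_{\Lip}\leq Ci^{2},\qquad
\|f_{i}\|_{L^{2}}^{2}\geq C^{-1}i^{-2(d-1)}.
\]
Choose functions $g_{i}$ in $\Gamma\cap B(z,r/2)$ in the same way, and set
\[
J(x,y)=\max\big(|x-y|^{-d},r^{-d}\big)+1
+\sum_{i\geq1}\frac1i\big(f_{i}(x)g_{i}(y)+g_{i}(x)f_{i}(y)\big).
\]
The terms of the series have disjoint supports, so it converges uniformly and its sum is
at most one in absolute value. Hence $J$ is continuous off the diagonal and comparable to
$|x-y|^{-d}$.

Suppose that $Q_{\gamma}=\D_{J}$ for some admissible $\gamma\in L^{p}(\omega)$, with
$p\geq1$ and $p>\frac{d-1}{2}$. Fix $k$ such that $k(1-\theta)/d>4d+1$. For every $n$, the
space $Y_{k,n}$ of proposition~\ref{prop:rank} contains a non-zero function
$f=\sum_{i\leq kn+1}\alpha_{i}f_{i}$. We normalise it so that
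$\max_{i}|\alpha_{i}|=|\alpha_{l}|=1$ for some index $l$. The first two terms of $J$ are
constant on the product of the supports of $f$ and $g_{l}$, and $f$ has zero mean. By
\eqref{eq:disjoint},
\[
|Q_{\gamma}(f,g_{l})|=\frac1l\,\|f_{l}\|_{L^{2}}^{2}\|g_{l}\|_{L^{2}}^{2}
\geq c_{k}\,n^{3-4d}.
\]
On the other hand $\|f\|_{\Lip}\|g_{l}\|_{\Lip}\leq C_{k}n^{4}$, so
proposition~\ref{prop:rank} bounds the same quantity by $C_{k}n^{4-k(1-\theta)/d}$. These
two estimates are incompatible for large $n$, and theorem~\ref{thm:sharp} is proved.

When $d=3$, this kernel is thus the response of a scalar conductivity in $L^{1}(\omega)$,
by corollary~\ref{cor:range}, and of no admissible conductivity in $L^{p}(\omega)$ with
$p>1$.

\appendix
\section{Additional proofs}\label{app:A}

\begin{proof}[Proof of lemma~\ref{lem:douglas}]
Let $G$ be the positive Dirichlet Green function of $-\divx(\gamma\nabla\,\cdot)$ in
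$\omega$. It is symmetric, and smooth up to the boundary away from the diagonal. Write
$\varrho(z)=\dist(z,\Gamma)$. We use the following published estimate. For $d\geq3$, a
smooth bounded domain and a regular conductivity, $G(z,z')$ is bounded above and below by
positive multiples of
\[
|z-z'|^{2-d}\min\Big(1,\frac{\varrho(z)\varrho(z')}{|z-z'|^{2}}\Big).
\]
See \cite{Zhao} for the Laplacian, and \cite{HS} for the comparison with variable
coefficients.

The Poisson kernel $P(z,y)$ is the inward conormal derivative of $G(z,\cdot)$ at $y$. It is
therefore comparable to $\varrho(z)|z-y|^{-d}$. For $x\neq y$ in $\Gamma$, let
$J_{\gamma}(x,y)$ be the inward conormal derivative of $P(\cdot,y)$ at $x$. It is smooth,
symmetric and comparable to $|x-y|^{-d}$.

Let $\Lambda$ be the Dirichlet-to-Neumann map. Take $f\in C^{\infty}(\Gamma)$ and
$x\in\Gamma$, and put $F=(f-f(x))^{2}$. Then $F(x)=0$ and $F(y)\leq C|x-y|^{2}$. Along the
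inward conormal $z_{t}=x-t\gamma(x)n(x)$ we have $P(z_{t},y)\leq Ct|x-y|^{-d}$ for small
$t>0$. By dominated convergence,
\begin{align*}
\Lambda(f^{2})(x)-2f(x)\Lambda f(x)&=\Lambda F(x)
=-\lim_{t\to0}\frac1t\int_{\Gamma}P(z_{t},y)F(y)\dd\sigma(y)\\
&=-\int_{\Gamma}J_{\gamma}(x,y)\big(f(y)-f(x)\big)^{2}\dd\sigma(y).
\end{align*}
Integrating in $x$ and using $\int_{\Gamma}\Lambda(f^{2})=0$, we obtain
$Q_{\gamma}(f)=\D_{J_{\gamma}}(f)$. Both forms are continuous on $H^{1/2}(\Gamma)$, the
second because $J_{\gamma}\leq C|x-y|^{-d}$. The identity extends to that space by density.
\end{proof}

\end{document}
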